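\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hreg}{\mathfrak{h}^{\mathrm{reg}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
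\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bl}{{\boldsymbol{\lambda}}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Versal Deformations via Slodowy Slices]{The Versal Deformation of Quotient Surface Singularities via Slodowy Slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite subgroup $H\leq\mathrm{GL}(2,\C)$, the semiuniversal deformation of $\C^2/H$ is constructed from the simple Lie algebra whose Dynkin diagram underlies the resolution graph. The construction gives the whole base space, with its scheme structure. A versal base is cut out, in a product of partial Grothendieck resolutions of a Slodowy slice, by one incidence condition for each pair of factors. The irreducible components correspond to Weyl group orbits of certain tuples of weights, which determine their dimensions, Milnor lattices and monodromy groups. This extends the theorem of Brieskorn, Grothendieck and Slodowy from $\mathrm{SL}(2,\C)$ to $\mathrm{GL}(2,\C)$.
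\end{abstract}
\maketitle

\section{Introduction}
All deformations of a Kleinian singularity can be read off from a simple Lie algebra. This paper shows that the same holds for every quotient surface singularity, although the deformation space is then in general neither irreducible nor reduced. The Lie algebra is found by forgetting the self-intersection numbers in the resolution graph.

\subsection{Motivation and Background}
Let $H\leq\mathrm{SL}(2,\C)$ be finite, and let $\g$ be the simple Lie algebra of the same type. Grothendieck conjectured, and Brieskorn proved, that the adjoint quotient of $\g$ restricts on a subregular slice to the semiuniversal deformation of $\C^2/H$ \cite{Br70,Sl}. Kronheimer \cite{Kr} and Cassens--Slodowy \cite{CS} later obtained this family from the McKay quiver.

For $H\leq\mathrm{GL}(2,\C)$ the base space can have several components \cite{Pi74}. One of them, the Artin component, carries the deformations that resolve simultaneously after base change \cite{Ar}. For cyclic $H$ it was computed by Riemenschneider \cite{Ri}. Makonzi \cite{Ma22}, with the aim of carrying the Kleinian theory over to $\mathrm{GL}(2,\C)$, recovered this family and its simultaneous resolution from the quiver of the reconstruction algebra; see also \cite{Ka,Ma23}. Such constructions deform the minimal resolution, or an algebra derived equivalent to it, so they do not reach the other components.

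Equations for the entire base are known for cyclic $H$, through the theses of Arndt, Brohme and Hamm; see \cite{St09}. De Jong and van Straten described the base for rational quadruple points \cite{dJvS91}, for rational singularities with reduced fundamental cycle \cite{dJvS94}, and for sandwiched singularities \cite{dJvS98}. These classes miss quotient singularities of arbitrarily high multiplicity, since a graph containing a $D_4$ of $(-2)$-curves is never sandwiched \cite{St17}. Park--Shin \cite{PS} have recently given a procedure that applies to any normal surface singularity, using the Hilbert scheme of an auxiliary compactification.

More is known about the components. Koll\'ar--Shepherd-Barron \cite{KSB} used the minimal model program to match them with P-resolutions, and showed that their normalisations are smooth. Behnke--Christophersen \cite{BC} found their monodromy covers. The P-resolutions were enumerated by continued fractions in the cyclic case \cite{Ch,St91}, and family by family for the other groups \cite{St93,HJS}.

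\subsection{Main Results}
Say that a surface singularity $X$ has \emph{Dynkin shape} if its minimal resolution graph is a Dynkin diagram $\Gamma$ of type $A$, $D$ or $E$, made of smooth rational curves with arbitrary self-intersections $-b_i\leq-2$. Every quotient singularity has Dynkin shape. Let $r$ be the number of vertices, and let $i_1,\ldots,i_m$ be a list in which each vertex $i$ appears $b_i-2$ times.

Let $\g$ be the simple Lie algebra of type $\Gamma$, with Cartan subalgebra $\h$, Weyl group $W$ and fundamental weights $\omega_i$. Let $S\to\h/W$ be a subregular Slodowy slice, with fibres $V_h$, and set
\[
S_i=\{(\xi,\fp)\mid \fp \text{ a maximal parabolic subalgebra of type } i,\ \xi\in S\cap\fp\}.
\]
Over a regular $h\in\h$, a point of $S_i$ amounts to a point $\xi\in V_h$ and a weight $\lambda\in W\omega_i$. For $\lambda\in W\omega_i$ and $\mu\in W\omega_j$ put
\[
\delta(\lambda,\mu)=\ip{\omega_i}{\omega_j}-\ip{\lambda}{\mu}\in\ZZ_{\geq0}.
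\]
Let $\Sigma_{ij}\subseteq S_i\times S_j$ be the reduced closure of the set of pairs $(\xi,\lambda),(\xi',\mu)$, over a common regular $h$, such that
\begin{equation}\label{eq:Sigma}
\delta(\lambda,\mu)=0,\qquad\text{or}\qquad \delta(\lambda,\mu)=1\ \text{ and }\ \xi=\xi'.
\end{equation}
Form the scheme-theoretic intersection
\begin{equation}\label{eq:D}
\cD=\{\sigma\in S_{i_1}\times_{\h/W}\cdots\times_{\h/W}S_{i_m}\mid(\sigma_k,\sigma_l)\in\Sigma_{i_ki_l}\text{ for all }k<l\}.
\end{equation}
The fibre of $S_i$ above the subregular nilpotent is a projective line $E_i$. Choose distinct general points $p_k\in E_{i_k}$, and write $\bp=(p_1,\ldots,p_m)$.

\begin{theorem}[\ref{thm:versal}]\label{thm:intro1}
For any singularity $X$ of Dynkin shape, in particular for any quotient surface singularity, $(\cD,\bp)$ is the base of an explicit versal deformation of $X$. Fixing one coordinate along each $E_{i_k}$ gives the semiuniversal deformation.
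\end{theorem}

For $m=0$ this is the Kleinian theorem. In general, the family is obtained by blowing up $V_h$ at the points $\xi_k$.

Call a tuple $\bl\in W\omega_{i_1}\times\cdots\times W\omega_{i_m}$ \emph{admissible} if $\{1,\ldots,m\}$ has a partition into \emph{blocks} such that, for $k\neq l$, the number $\delta(\lambda_k,\lambda_l)$ is $1$ when $k$ and $l$ lie in the same block and is $0$ otherwise.

\begin{theorem}[\ref{thm:components}]\label{thm:intro2}
For any quotient surface singularity, the irreducible components of the semiuniversal base are in bijection with the $W$-orbits of admissible tuples. If $\bl$ has $s$ blocks, then its component has dimension $r+2s-m$ and Milnor number $r+s-m$, and the monodromy group is the stabiliser of $\bl$ in $W$.
\end{theorem}

The integral homology and the intersection form of the Milnor fibre are obtained as well. Both the statement and its proof are the same for cyclic, dihedral, tetrahedral, octahedral and icosahedral groups, and neither uses P-resolutions.

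The idea of placing $X$ on a modification of a simpler surface, and of recording which blown up points coincide, is due to de Jong--van Straten \cite{dJvS98}, for whom that surface is $\C^2$. Here it is a Kleinian singularity, a presentation that Stevens used to study adjacencies \cite{St17}. The main new step is that flatness can be tested on two exceptional curves at a time. This reduces Theorem~\ref{thm:intro1} to quadruple points, where \cite{dJvS91} applies.

\medskip
Section~\ref{sec:prelim} collects what is needed on graphs, weights and Slodowy slices. Section~\ref{sec:gluing} proves the pairwise flatness criterion, which Section~\ref{sec:versal} uses to construct the versal deformation. The components are determined in Section~\ref{sec:components}.

\subsection*{Conventions}
The ground field is $\C$. Singularities are analytic germs, and a space projective over a germ is identified with the corresponding scheme over its local ring. Roots have square length $2$. We write $\alpha_i$ for the simple roots, $s_i$ for the simple reflections, $Q$ for the root lattice, $\rho=\sum\omega_i$, and $W_\lambda$ for the stabiliser of $\lambda$.

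\section{Preliminaries}\label{sec:prelim}
This section relates $X$ to the Kleinian singularity with the same graph, and gives local equations for the correspondences $\Sigma_{ij}$.

\subsection{Singularities of Dynkin Shape}\label{sub:shape}
By \cite{Br68}, the graph of a quotient singularity is a chain or a star with three arms. For a star, the first arm is $[2]$ and the second is $[2]$, $[3]$ or $[2,2]$; in the last case the third arm has at most four vertices. Thus quotient singularities have Dynkin shape. Taking the whole chain, or the centre together with the third arm, shows that they also satisfy the following condition, which is used only in Section~\ref{sec:components}.
\begin{itemize}
\item[$(*)$] There is a chain $c,c+1,\ldots,n$ in $\Gamma$, in which only $c$ may have neighbours outside the chain, such that $i_k$ lies outside the chain for at most one $k$.
\end{itemize}

Singularities of Dynkin shape appear in Laufer's list \cite{La}; see \cite{St17}. So they are determined by their graphs, and by Laufer's criterion for tautness \cite{La2} the minimal resolution $(\widetilde X,E)$ satisfies
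\begin{equation}\label{eq:taut}
H^1(\widetilde X,T_{\widetilde X}(-\log E))=0.
\end{equation}

Let $V$ be the Kleinian singularity of type $\Gamma$, and $\widetilde V$ its minimal resolution, with exceptional curves $E_i$. Write $E_i^\circ$ for the points of $E_i$ on no other $E_j$, and choose distinct points $p_k\in E_{i_k}^\circ$. For $T\subseteq\{1,\ldots,m\}$, blow up the $p_k$ with $k\in T$ and contract the strict transforms of all the $E_i$. This gives a normal surface $Z_T\to V$, with one exceptional curve $F_k$ for each $k\in T$, and one singular point $o$. The germ $X_T=(Z_T,o)$ is rational, since $V$ is. For $T=\{1,\ldots,m\}$ we write $Z=Z_T$, and then $(Z,o)\cong X$.

\begin{lemma}[cf.\ \cite{St17}]\label{lem:mult}
$X_T$ has multiplicity $|T|+2$. If $|T|=2$, then the blowup of $X_T$ at $o$ has no point of multiplicity four.
\end{lemma}
\begin{proof}
View the fundamental cycle $D=\sum D_iE_i$ of $X_T$ as an element of $Q$. The equation $p_a(D)=0$ reads
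\[
\ip DD+\sum_{k\in T}(D_{i_k}^2-D_{i_k})=2.
\]
So $D$ is a root with $D_{i_k}=1$ for $k\in T$, and the multiplicity is $-D^2=|T|+2$.

By \cite{Tj}, the singularities of the blowup arise by contracting the $E_i$ with $D\cdot E_i=0$. They have Dynkin shape. If $T=\{k,l\}$ and one of them has multiplicity four, then its graph contains the path from $i_k$ to $i_l$. With $\gamma$ the sum of the simple roots on this path, $0=D\cdot\gamma=-\ip D\gamma-2$. Hence $D=-\gamma$, which is absurd.
\end{proof}

\subsection{Weights}
A weight has \emph{type} $i$ if it lies in $W\omega_i$. Two such weights are \emph{incident} if $\delta=0$, and \emph{adjacent} if $\delta=1$. A root $\beta$ \emph{separates} $\lambda$ and $\mu$ if $\ip\beta\lambda\ip\beta\mu<0$.

\begin{lemma}\label{lem:weights}
Let $\lambda,\mu$ have types $i,j$, and let $\gamma$ be the sum of the simple roots on the path from $i$ to $j$.
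\begin{enumerate}
\item The pair $(\lambda,\mu)$ is incident if and only if it is $W$-conjugate to $(\omega_i,\omega_j)$. It is adjacent if and only if it is conjugate to $(\omega_i,\omega_j-\gamma)$.
\item If $\lambda,\mu$ are adjacent and $\beta$ separates them, then $\lambda,s_\beta\mu$ are incident.
\item If a weight whose type lies on the path from $i$ to $j$ is incident to both $\lambda$ and $\mu$, then $\lambda,\mu$ are incident.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Note that $\omega_j-\gamma=s_\gamma\omega_j$, and that the two displayed pairs have $\delta=0$ and $\delta=1$. Conversely, we may assume that $\lambda=\omega_i$ and that $\ip\mu{\alpha_t}\geq0$ for $t\neq i$. The difference $\omega_j-\mu$ is a sum of simple roots, in which $\alpha_i$ occurs $\delta(\lambda,\mu)$ times. If it is nonzero, its support is connected and contains $j$. Put $\mu_0=\omega_j$ if $\delta=0$, and $\mu_0=\omega_j-\gamma$ if $\delta=1$. Then $\eta=\mu_0-\mu$ is a sum of simple roots other than $\alpha_i$. Since $\mu_0$ and $\mu$ have equal length, $2\ip\mu\eta+\ip\eta\eta=0$, and so $\eta=0$.

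(2) holds because $\ip\lambda{s_\beta\mu}>\ip\lambda\mu$.

(3) Take the third weight to be $\omega_t$. By (1), $\lambda\in W_{\omega_t}\omega_i$ and $\mu\in W_{\omega_t}\omega_j$. The case $t\in\{i,j\}$ is clear. Otherwise $i$ and $j$ lie in different components of $\Gamma\setminus\{t\}$, and $W_{\omega_t}$ is the product of the Weyl groups of these components.
\end{proof}

Given a root subsystem $\Psi$ with a positive system, write $\lambda^+$ for the $\Psi$-dominant member of $W_\Psi\lambda$. We will use two standard facts: $\ip{\lambda^+}{\mu^+}\geq\ip\lambda\mu$, and if no root of $\Psi$ separates $\lambda$ and $\mu$, then one element of $W_\Psi$ makes both dominant.

\subsection{Partial Grothendieck Resolutions}
Let $\chi\colon S\to\h/W$ be the adjoint quotient on a Slodowy slice through a subregular nilpotent. For a dominant weight $\lambda$, let $S_\lambda$ be the variety of pairs $(\xi,\fp)$, where $\fp$ is conjugate to the parabolic subalgebra defined by $\lambda$ and $\xi\in S\cap\fp$. Thus $S_0=S$ and $S_{\omega_i}=S_i$. The adjoint quotient of the Levi factor gives $\chi_\lambda\colon S_\lambda\to\h/W_\lambda$.

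\begin{theorem}[{\cite{Br70,Sl}; \cite{Wa79,Pi83}, \cite[Theorem 1]{KM}}]\label{thm:classical}
The central fibre $Y_\lambda$ of $\chi_\lambda$ is obtained from $\widetilde V$ by contracting the $E_i$ with $\ip\lambda{\alpha_i}=0$, and $\chi_\lambda$ is the semiuniversal deformation of $Y_\lambda$. The map $\chi_\rho$ is smooth, and its fibres are the minimal resolutions of those of $\chi$.
\end{theorem}

For an arbitrary weight $\lambda=w\lambda_0$, with $\lambda_0$ dominant, set
\[
\cY_\lambda=\{(\sigma,h)\in S_{\lambda_0}\times\h\mid\chi_{\lambda_0}(\sigma)=W_{\lambda_0}w^{-1}h\}.
\]
This depends only on the facet of the root hyperplane arrangement that contains $\lambda$. There is a projective morphism $\cY_\mu\to\cY_\lambda$ over $\h$ whenever $\lambda$ is in the closure of the facet of $\mu$. It is an isomorphism above every point at which $\cY_\lambda\to\h$ is smooth. In particular all the $\cY_\lambda$ are identified with $\cY_0$ over $\hreg$, which explains the description of $S_i$ in the introduction. An element $w\in W$ maps $\cY_\lambda$ to $\cY_{w\lambda}$ by $(\sigma,h)\mapsto(\sigma,wh)$, and this is the identity on central fibres.

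Near a chain of curves, these spaces have the familiar type $A$ form.

\begin{lemma}\label{lem:chain}
Let $j_1,\ldots,j_d$ be a path in $\Gamma$, and $\nu$ the sum of the $\omega_i$ with $i$ off the path. Define linear forms $h_0,\ldots,h_d$ on $\h$ by $\sum h_a=0$ and $h_{a-1}-h_a=\alpha_{j_a}$. Near the singular point of $Y_\nu$ there are $W_\nu$-invariant functions $x,y,z$ which identify $\cY_\nu$ with
\[
\{xy=(z-h_0)\cdots(z-h_d)\}\subseteq\C^3\times\h,
\]
and identify $\cY_\rho$ with the closure of the graph of the functions
\[
u_a=x\big/\textstyle\prod_{b<a}(z-h_b),\qquad 1\leq a\leq d.
\]
Here $u_a$ maps $E_{j_a}$ isomorphically to $\PP^1$. We may assume that $u_1$ and $u_d$ are finite and nonzero at finitely many given points of $E_{j_1}^\circ$ and $E_{j_d}^\circ$ respectively.
\end{lemma}
\begin{proof}
The Levi factor $\mathfrak l$ for $\nu$ is the sum of $\mathfrak{sl}_{d+1}$ and its centre. Since $S$ is transverse to the adjoint orbits, taking the Levi component of $\xi\in\fp$ gives locally a map $S_\nu\to\mathfrak l$ transverse to the adjoint orbits. Under it, $\chi_\nu$ and $S_\rho$ are the pullbacks of the adjoint quotient and the Grothendieck resolution of $\mathfrak l$. The singular point goes to a subregular nilpotent and $\dim S_\nu=r+2$, so $S_\nu$ is locally a subregular slice in $\mathfrak l$. This reduces the first assertions to type $A$, where they are classical; see \cite{KM}.

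For the last, the substitution $z\mapsto z+cx$, with $y$ changed so as to preserve the equation, adds $c$ to $1/u_1$. Likewise $z\mapsto z+cy$ adds $c$ to $u_d$. A general composition of the two has the required property.
\end{proof}

For weights $\lambda,\mu$, let $\cB_{\lambda,\mu}\subseteq\cY_\lambda\times_\h\cY_\mu$ be the closure of the graph of the birational map $\cY_\lambda\dashrightarrow\cY_\mu$.

\begin{lemma}\label{lem:B}
Let $(\lambda,\mu)=(\omega_i,\omega_j-\gamma)$, and let $p\in E_i^\circ$ and $q\in E_j^\circ$ be distinct. Apply Lemma~\ref{lem:chain} to the path from $i$ to $j$, and put
\[
g(z)=(z-h_1)\cdots(z-h_d),\qquad u=\frac{x}{z-h_0},\qquad u'=\frac{x}{g(z)}.
\]
Then $(h,z,u)$ are coordinates on $(\cY_\lambda,p)$ and $(h,z,u')$ are coordinates on $(\cY_\mu,q)$. Writing $z'$ for the second copy of $z$, the germ of $\cB_{\lambda,\mu}$ at $(p,q)$ is
\begin{equation}\label{eq:B}
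z'=z,\qquad u\,(z-h_0)=u'g(z).
\end{equation}
It is smooth, with coordinates $(h,u,u')$.
\end{lemma}
\begin{proof}
We have $(\cY_\lambda,p)=(\cY_\rho,p)$ and $(\cY_\mu,q)=(\cY_{s_\gamma\rho},q)$. The reflection $s_\gamma$ exchanges $h_0$ and $h_d$, so it carries $u_d$ to $u'$. This gives the coordinates. The equations \eqref{eq:B} say that the two points have the same image in $\cY_\nu$. Since $u(p)\neq0$, and $u(p)\neq u'(q)$ when $d=1$, they can be solved for $z$ and $z'$. So they define a germ that is smooth over $\h$, and this germ is the closure of its part over $\hreg$.
\end{proof}

By Lemma~\ref{lem:weights}(1), $\Sigma_{ij}=\Sigma^0_{ij}\cup\Sigma^1_{ij}$, where $\Sigma_{ij}^0$ is the image of $\cY_{\omega_i}\times_\h\cY_{\omega_j}$ and $\Sigma^1_{ij}$ is the image of $\cB_{\omega_i,\omega_j-\gamma}$. Both maps are finite, with one point above $(p,q)$. Hence the germs of $\Sigma^0_{ij}$ and $\Sigma^1_{ij}$ at $(p,q)$ are irreducible, of dimensions $r+4$ and $r+2$. They are disjoint over $\hreg/W$, so neither contains the other.

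\section{Deformations of Modifications}\label{sec:gluing}
This section shows that a deformation of a modification is determined one exceptional curve at a time, and that the only constraints come from pairs of curves.

\subsection{The Pairwise Criterion}
In this subsection $V$ may be any rational surface singularity. A \emph{modification} of $V$ is a projective birational morphism $Z\to V$ with $Z$ normal. Let $\cV$ be a deformation of $V$ over a local analytic algebra $A$, with local ring $\cR$. A \emph{deformation of $Z$ over $\cV$} is a projective $\cR$-scheme $\cZ$, flat over $A$, with closed fibre $Z$.

Any morphism $\pi\colon Z\to Z'$ of modifications has $R\pi_*\cO_Z=\cO_{Z'}$. So a deformation of $Z$ \emph{blows down} to a unique deformation of $Z'$ to which $\pi$ lifts, and this commutes with base change \cite{Wa76}.

Let $\cM$ be the localisation of $\cR$ at the prime $\fm_A\cR$. Every $\cZ\to\Spec\cR$ is an isomorphism over $\Spec\cM$. Over an Artinian $A$, a map of flat modules is injective as soon as it is so modulo $\fm_A$. In that case $\cO_\cZ$ is therefore a subsheaf of the constant sheaf $\cM$, and $\cZ$ has no nontrivial automorphisms over $\cV$.

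Let $F_1,\ldots,F_m$ be the exceptional curves of $Z$, and let $Z_T$ be obtained by contracting the $F_k$ with $k\notin T$. Suppose given deformations $\cZ_k$ of $Z_k=Z_{\{k\}}$ over $\cV$. Their \emph{join} is the scheme-theoretic closure of $\Spec\cM$ in $\cZ_1\times_\cV\cdots\times_\cV\cZ_m$. Choose a curve germ $C_k$ meeting $F_k$ transversally at a general point, and when $A$ is Artinian put
\[
\cR_k=\Gamma(Z_k\setminus C_k,\cO_{\cZ_k})\subseteq\cM.
\]

\begin{prop}\label{prop:pairs}
For $A$ Artinian, the following are equivalent.
\begin{enumerate}
\item Some deformation of $Z$ over $\cV$ blows down to every $\cZ_k$.
\item For all $k\neq l$, some deformation of $Z_{\{k,l\}}$ blows down to $\cZ_k$ and $\cZ_l$.
\item $\cR_k\cR_l\subseteq\cR_k+\cR_l$ for all $k\neq l$.
\end{enumerate}
The deformation in \textnormal{(1)} is then unique, and is the join of the $\cZ_k$.
\end{prop}
\begin{proof}
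The open set $Z_T^\circ=Z_T\setminus\bigcup_{k\in T}C_k$ is affine, since $\sum_{k\in T}C_k$ is ample. Let $\cZ_T$ be a deformation that blows down to the $\cZ_k$ with $k\in T$. The $C_k$ are disjoint, $\cZ_T$ agrees with $\cZ_k$ near $C_k$, and $H^1(\cO_{\cZ_T})=0$. So the local cohomology sequence gives
\begin{equation}\label{eq:partial}
\Gamma(Z_T^\circ,\cO_{\cZ_T})/\cR=\bigoplus_{k\in T}H^1_{C_k}(\cO_{\cZ_k})=\bigoplus_{k\in T}\cR_k/\cR.
\end{equation}
Thus $\Gamma(Z_T^\circ,\cO_{\cZ_T})=\sum_{k\in T}\cR_k$, which proves (2)$\Rightarrow$(3). As the $C_k$ can be moved, it also shows that $\cZ_T$ is a closed subscheme of the fibre product of the $\cZ_k$, and so equals their join. Blowing down gives (1)$\Rightarrow$(2).

Assume (3), and let $P$ be the pushout of the modules $\cR_k$ along $\cR$. It is flat over $A$, because $\cR$ and the $\cR_k/\cR$ are. By \eqref{eq:partial} for $A=\C$, its reduction is $\Gamma(Z^\circ,\cO_Z)$. Hence $P\to\cM$ is injective. Its image $\sum\cR_k$ is a ring by (3), and so defines a deformation of $Z^\circ$ which maps to every $\cZ_k$. On $Z\setminus\bigcup_{l\neq k}F_l$ the map $Z\to Z_k$ is an open immersion, so by flatness this deformation agrees with $\cZ_k$ on the overlap. These open sets and $Z^\circ$ cover $Z$, and the corresponding subsheaves of $\cM$ glue to give (1).
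\end{proof}

\begin{cor}\label{cor:convergent}
Let $A$ be any local analytic algebra. If the conditions of Proposition~\ref{prop:pairs} hold modulo every power of $\fm_A$, then the join of the $\cZ_k$ is a deformation of $Z$ over $\cV$.
\end{cor}
\begin{proof}
Lift $C_k$ to a Cartier divisor $\cC_k$ on $\cZ_k$, and put $\cR_k^N=H^0(\cO_{\cZ_k}(N\cC_k))$. These are finite $\cR$-modules, and they commute with base change. Their pushout $P^N$ along $\cR$ is flat over $A$, with reduction $H^0(\cO_Z(N\sum C_k))$. It embeds in $\cM$, by the Artinian case and Krull's intersection theorem.

Let $\phi\in\cR_k^N\cR_l^N$ and $L=\cR_k^N+\cR_l^N$. The argument for \eqref{eq:partial}, with poles of order at most $N$, gives $\phi\in L+\fm_A^q\cM$ for all $q$. Choose $f\in\cR\setminus\fm_A\cR$ with $f\phi\in\cR$ and $fL\subseteq\cR$. Since $\cR\cap\fm_A^q\cM=\fm_A^q\cR$, we have $f\phi\in\bigcap_q(fL+\fm_A^q\cR)=fL$. So $\phi\in L$, and $\bigcup_NP^N$ is a ring. It is the ring of the join in the chart $\prod(\cZ_k\setminus\cC_k)$, and it is flat with reduction $\Gamma(Z^\circ,\cO_Z)$. As the $C_k$ vary, these charts cover the fibre product.
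\end{proof}

\subsection{Deformations over the Slice}
From now on $V$ is again Kleinian. For a modification $Z'$ and a local Artinian algebra $A$, let $\Def^S_{Z'}(A)$ be the set of pairs $(t,\cZ')$. Here $t$ is an $A$-point of $(\h/W,0)$, and $\cZ'$ is a deformation of $Z'$ over $V_t=S\times_{\h/W}\Spec A$, taken up to isomorphism over $V_t$. There are no automorphisms, so by Schlessinger's criterion this functor is pro-representable as soon as its tangent space is finite dimensional.

\begin{lemma}\label{lem:functor}
\begin{enumerate}
\item The map $\Def^S_{Z_T}\to\Def_{X_T}$ is smooth.
\item For $\lambda$ dominant, $\Def^S_{Y_\lambda}$ is pro-represented by $(\h/W_\lambda,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a small extension $A'\to A$, a pair $(t,\cZ)$ over $A$, and a lift of the germ of $\cZ$ at $o$. Since $Z_T$ is smooth elsewhere, the obstruction to lifting $\cZ$ compatibly lies in $H^2(Z_T,T_{Z_T})=0$. The lift blows down to a lift of $V_t$. By versality of $\chi$, this is $V_{t'}$ for a lift $t'$ of $t$.

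(2) The family $\chi_\lambda$ gives maps $(\h/W_\lambda,0)\to\Def^S_{Y_\lambda}\to\Def_{Y_\lambda}$, whose composition is bijective on tangent spaces. As $\h/W_\lambda$ is smooth, it suffices to show that the second map is injective on tangent spaces. Let $(t,\cZ)$ be a first order pair with $\cZ$ abstractly trivial. Then its blowdown $V_t$ is trivial, so $t=0$. The morphism $\cZ\to V_t$ is thus given by a derivation of $\cO_V$. Derivations lift to $\widetilde V$ \cite{BW}, and hence to $Y_\lambda$, so the pair is trivial.
\end{proof}

\section{The Versal Deformation}\label{sec:versal}
This section computes $\Def^S_{Z_T}$ when $|T|$ is one or two, and deduces the general case.

\subsection{One Point}
Let $i=i_k$. A map $\sigma\colon\Spec A\to(S_i,p_k)$ gives a deformation $S_i\times_{\h/W_{\omega_i}}\Spec A$ of $Y_{\omega_i}$, together with a section through $p_k$. Blow up the section, and blow the result down to a deformation $\cZ_k(\sigma)$ of $Z_k$.

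\begin{prop}\label{prop:one}
Via $\sigma\mapsto\cZ_k(\sigma)$, the germ $(S_i,p_k)$ pro-represents $\Def^S_{Z_k}$.
\end{prop}
\begin{proof}
Let $Z'$ be the blowup of $Y_{\omega_i}$ at the smooth point $p_k$. Every deformation of $Z'$ is the blowup, along a unique section, of its blowdown to $Y_{\omega_i}$. So $(S_i,p_k)$ pro-represents $\Def^S_{Z'}$ by Lemma~\ref{lem:functor}(2). It remains to show that each deformation $\cZ$ of $Z_k$ is the blowdown of a unique deformation of $Z'$. We follow Lipman \cite{Li}.

By Lemma~\ref{lem:mult}, $X_k$ is a rational triple point, and $Z'$ is obtained from its minimal resolution by contracting the $(-2)$-curves. So $X_k\subseteq\C^4$ is defined by the maximal minors of a $2\times3$ matrix, whose cokernel is the canonical sheaf $\omega_{X_k}$. Moreover $Z'=\PP(\omega_{Z_k})$, which over $X_k$ is a complete intersection in $\C^4\times\PP^1$ \cite{Tj,Li}. By the Hilbert--Burch theorem, $\cZ$ is given near $o$ by perturbing the matrix. Hence $\PP(\omega_{\cZ/A})$ is flat, and is a deformation of $Z'$ that blows down to $\cZ$.

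If $\pi\colon\cZ'\to\cZ$ is another, then duality gives $R\pi_*\omega_{\cZ'/A}=\omega_{\cZ/A}$. The induced map $\pi^*\omega_{\cZ/A}\to\omega_{\cZ'/A}$ is surjective and defines an isomorphism $\cZ'\to\PP(\omega_{\cZ/A})$, since both statements hold on the closed fibre.
\end{proof}

\subsection{Two Points}
We need the following case of the theorem of de Jong--van Straten.

\begin{theorem}[\cite{dJvS91}]\label{thm:quadruple}
Consider a rational quadruple point whose blowup has no quadruple point. Its semiuniversal base is the product of a smooth germ and
\[
\{t_0t_1=t_0t_2=t_0t_3=0\}\subseteq\C^4.
\]
\end{theorem}

Let $k\neq l$, and write $i=i_k$ and $j=i_l$. By Propositions~\ref{prop:pairs} and~\ref{prop:one}, blowing down embeds $\Def^S_{Z_{\{k,l\}}}$ in the completion of $S_i\times_{\h/W}S_j$ at $(p_k,p_l)$. It is therefore pro-represented by a closed formal subscheme $\cD_{kl}$.

\begin{prop}\label{prop:two}
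$\cD_{kl}$ is the completion of $\Sigma_{ij}$ at $(p_k,p_l)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:mult}, Lemma~\ref{lem:functor}(1) and Theorem~\ref{thm:quadruple}, $\cD_{kl}$ is reduced and has two components, whose dimensions differ by two. Also $\dim\cD_{kl}\leq\dim(S_i\times_{\h/W}S_j)=r+4$. The germs of $\Sigma^0_{ij}$ and $\Sigma^1_{ij}$ have dimensions $r+4$ and $r+2$, and neither contains the other. So it suffices to show that both lie in $\cD_{kl}$. For this we check that every Artinian point of the two spaces which cover them maps into $\cD_{kl}$.

\smallskip
\noindent\emph{Case 1: $\Sigma^0_{ij}$.} Near $(p_k,p_l)$ we have $\cY_{\omega_i}\times_\h\cY_{\omega_j}=\cY_\rho\times_\h\cY_\rho$. An $A$-point is a deformation of $\widetilde V$ with two disjoint sections. Blowing up both and blowing down gives the required deformation of $Z_{\{k,l\}}$.

\smallskip
\noindent\emph{Case 2: $\Sigma^1_{ij}$.} Use the notation of Lemma~\ref{lem:B}, and put $v=1/u'=y/(z-h_0)$. An $A$-point of $\cB_{\omega_i,\omega_j-\gamma}$ consists of an $A$-point $h$ of $(\h,0)$ and of values $z_0,u_0,v_0\in A$ satisfying
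\[
(z_0-h_0)u_0v_0=g(z_0).
\]
Let $U$ be the $A_d$ singularity of $Y_\nu$, and define its modifications $U_k,U_l,U_{\{k,l\}}$ as in \S\ref{sub:shape}. The point $h$ deforms $U$ to
\[
\cR=A\{x,y,z\}/\big(xy-(z-h_0)g(z)\big).
\]
Blow up the given sections of $\cY_\rho$ and of $\cY_{s_\gamma\rho}$, and blow down. This gives deformations of $U_k$ and $U_l$ over $\cR$, to which we apply Proposition~\ref{prop:pairs}.

Take for $C_k$ and $C_l$ the strict transforms of $\{u=u(p_k)\}$ and $\{v=v(p_l)\}$. Then
\[
f=\frac{z-z_0}{u-u_0}\in\cR_k,\qquad f'=\frac{z-z_0}{v-v_0}\in\cR_l.
\]
On the closed fibre, $1/f$ is an equation of $C_k$ and $z$ is a coordinate on $C_k$. So induction on the order of the pole shows that $\cR[f]\to\cR_k$ is surjective modulo $\fm_A$, and hence surjective. Likewise $\cR_l=\cR[f']$.

Since $(z-h_0)uv=g(z)$, we have
\[
(z-h_0)\big((u-u_0)v+u_0(v-v_0)\big)=(z-z_0)\,\eta,
\qquad \eta=\frac{g(z)-g(z_0)}{z-z_0}-u_0v_0.
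\]
Multiplying by $(z-z_0)/\big((u-u_0)(v-v_0)\big)$ gives
\[
\eta\,ff'=y\,f'+u_0(z-h_0)\,f.
\]
At the origin $\eta$ takes the value $-u(p_k)/u'(p_l)$ if $d\geq2$, and $1-u(p_k)/u'(p_l)$ if $d=1$. So $\eta$ is a unit of $\cR$. Hence $ff'\in\cR f+\cR f'$, and by induction $\cR_k\cR_l\subseteq\cR_k+\cR_l$.

The two deformations therefore come from a deformation of $U_{\{k,l\}}$. Glue it into $\cY_\nu\times_\h\Spec A$, and blow down to a deformation of $Z_{\{k,l\}}$. By construction, the images of this deformation in $S_i$ and $S_j$ are the given $A$-points.
\end{proof}

\subsection{The General Case}
Let $\cD$ be as in \eqref{eq:D}. Over $(\cD,\bp)$ there are tautological deformations $\cZ_k=\cZ_k(\sigma_k)$. Write $\cZ$ for their join. For each $k$ choose a function $\theta_k$ on $(S_{i_k},p_k)$ that restricts to a local coordinate of $E_{i_k}$ centred at $p_k$.

\begin{theorem}\label{thm:versal}
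Let $X$ have Dynkin shape, and let $p_k\in E_{i_k}^\circ$ be any distinct points.
\begin{enumerate}
\item $\cZ\to(\cD,\bp)$ is flat with central fibre $Z$, and its germ at $o$ is a versal deformation of $X$.
\item Its restriction to $\cD'=\{\theta_1=\cdots=\theta_m=0\}$ is semiuniversal, and $(\cD,\bp)\cong(\cD',\bp)\times(\C^m,0)$.
\item If $\sigma=(\xi_k,\lambda_k)_k$ is near $\bp$ and lies over a regular $h$, then the fibre $\cZ_\sigma$ is the blowup of $V_h$ in the finite set $\{\xi_1,\ldots,\xi_m\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By Propositions~\ref{prop:pairs}, \ref{prop:one} and~\ref{prop:two}, the germ $(\cD,\bp)$ pro-represents $\Def^S_Z$. By Corollary~\ref{cor:convergent}, $\cZ$ is a deformation of $Z$, and by the uniqueness in Proposition~\ref{prop:pairs} its completion is the universal family. Lemma~\ref{lem:functor}(1) now shows that the classifying map $\kappa\colon(\cD,\bp)\to B$ to the semiuniversal base of $X$ is smooth.

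(2) Clearly $\dim\cD\leq r+2m$. The Artin component gives
\[
\dim B\geq h^1(T_{\widetilde X})\geq\textstyle\sum(b_i-1)=r+m.
\]
So the central fibre of $\kappa$ is smooth of dimension at most $m$. Over the germ of $\prod E_{i_k}\subseteq\cD$, the family is obtained by blowing up moving points of $\widetilde V$ and then blowing down. All the curves $E_i$ survive, so this deformation of $X$ is trivial by \eqref{eq:taut}. Hence the central fibre of $\kappa$ equals $\prod E_{i_k}$, and $(\kappa,\theta_1,\ldots,\theta_m)$ is an isomorphism onto $B\times(\C^m,0)$.

(3) The fibre of $\cZ_k$ at $\sigma$ is the blowup of $V_h$ at $\xi_k$, and $\cZ_\sigma$ is closed in the fibre product of these blowups. It is a normal surface, because $Z$ is. It is connected, because $\cO_\cZ$ has derived pushforward $\cO$ on $S\times_{\h/W}\cD$, compatibly with base change. So $\cZ_\sigma$ is the closure of the graph, which is the stated blowup.
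\end{proof}

\begin{example}\label{ex:cone}
For the cone $\frac1b(1,1)$ we have $S=\g=\mathfrak{sl}_2$ and $m=b-2$. The points $p_k$ are distinct Borel subalgebras $\mathfrak b_k$. For $\xi_k\in\mathfrak b_k$, let $t_k$ be its eigenvalue on the line fixed by $\mathfrak b_k$. In $\mathfrak b_k\oplus\mathfrak b_l$, the locus $\Sigma^0$ is the hyperplane $t_k=t_l$, and $\Sigma^1$ is the line $\xi_k=\xi_l$. So the semiuniversal base, first computed in \cite{Pi74}, is
\[
\{(\xi_k)\in\mathfrak b_1\oplus\cdots\oplus\mathfrak b_{b-2}\mid(t_k-t_l)(\xi_k-\xi_l)=0\text{ for all }k,l\}.
\]
\end{example}

\section{The Components}\label{sec:components}
This section first covers $\cD$ by subvarieties indexed by admissible tuples. Under condition $(*)$, it then shows that each of them passes through $\bp$ and has one branch there.

\subsection{Admissible Tuples}
For an admissible $\bl$, write $k\sim l$ if $k$ and $l$ lie in the same block, and let $s$ be the number of blocks. The space
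\[
\cN_\bl=\cY_{\lambda_1}\times_\h\cdots\times_\h\cY_{\lambda_m}
\]
is smooth at $\bp$, of dimension $r+2m$. Over $\hreg$ its points are tuples $(h,\xi_1,\ldots,\xi_m)$ with $\xi_k\in V_h$.

\begin{definition}
Let $\cK_\bl\subseteq\cN_\bl$ be the closure of the locus where $h$ is regular and $\xi_k=\xi_l$ whenever $k\sim l$. Let $\cD_\bl\subseteq\cD$ be its image under the finite map that forgets $h$.
\end{definition}

Both have dimension $r+2s$, and $\cD_\bl$ depends only on the $W$-orbit of $\bl$.

\begin{prop}\label{prop:cover}
Near $\bp$, the set $\cD$ is the union of the $\cD_\bl$.
\end{prop}
\begin{proof}
Let $\sigma\in\cD$ be near $\bp$, and choose $h\in\h$ above its image in $\h/W$. Let $\Psi$ be the system of roots that vanish at $h$, with the positive roots induced from $\g$. The stabiliser of $h$ is $W_\Psi$. So the weights $\lambda$ of type $i_k$ with $(\sigma_k,h)\in\cY_\lambda$ form one $W_\Psi$-orbit. Let $\lambda_k$ be its $\Psi$-dominant member.

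If two chambers share a wall $\beta=0$, the corresponding spaces $\cY$ are isomorphic where $\beta(h)\neq0$. Hence $\cY_\rho\cong\cY_{\rho'}$ over a neighbourhood of $h$, for any regular $\Psi$-dominant $\rho'$. Taking $\rho'=N\lambda_k+\rho$ with $N\gg0$ shows that $\cY_\rho\to\cY_{\lambda_k}$ is a morphism there. It is an isomorphism above $(\sigma_k,h)$, which is a smooth point of its fibre. Write $\widetilde\sigma_k\in\cY_\rho$ for the preimage. We claim that for $k\neq l$,
\begin{equation}\label{eq:claim}
\delta(\lambda_k,\lambda_l)=\begin{cases}1&\text{if }\widetilde\sigma_k=\widetilde\sigma_l,\\0&\text{otherwise.}\end{cases}
\end{equation}

Since $(\sigma_k,\sigma_l)\in\Sigma_{i_ki_l}$, there are $\lambda\in W_\Psi\lambda_k$ and $\mu\in W_\Psi\lambda_l$ which are either incident, or adjacent with $(\sigma_k,\sigma_l,h)\in\cB_{\lambda,\mu}$. Thus $\delta(\lambda_k,\lambda_l)\leq\delta(\lambda,\mu)\leq1$.

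Suppose that $\delta(\lambda_k,\lambda_l)=0$, and take $\rho'=N(\lambda_k+\lambda_l)+\rho$. Then $\cY_{\rho'}$ maps to both $\cY_{\lambda_k}$ and $\cY_{\lambda_l}$ over all of $\h$. In $\cY_{\rho'}$ the two lifts are close to the distinct points $p_k$ and $p_l$, so $\widetilde\sigma_k\neq\widetilde\sigma_l$.

Suppose that $\delta(\lambda_k,\lambda_l)=1$. Then $\lambda,\mu$ are adjacent, and by Lemma~\ref{lem:weights}(2) no root of $\Psi$ separates them. After applying $W_\Psi$ we may assume that $(\lambda,\mu)=(\lambda_k,\lambda_l)$. Near $h$, the variety $\cB_{\lambda,\mu}$ is the image of the proper map $\cY_\rho\to\cY_\lambda\times_\h\cY_\mu$. So $\widetilde\sigma_k=\widetilde\sigma_l$, and \eqref{eq:claim} is proved.

By \eqref{eq:claim}, $\bl$ is admissible. Since $\cY_\rho\to\h$ is smooth, the points $\widetilde\sigma_k$ can be moved to a regular fibre, keeping equal points equal. Hence $\sigma\in\cD_\bl$.
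\end{proof}

\subsection{Existence}
For the rest of the paper assume $(*)$, and fix an admissible $\bl$. Order the list so that the vertex outside the chain, if there is one, comes first, and the others follow in nondecreasing order. Then for $j<k<l$ the vertex $i_k$ lies on the path from $i_j$ to $i_l$. By Lemma~\ref{lem:weights}(3), the blocks are intervals. Call $k$ a \emph{link} if $k\sim k+1$. There are $m-s$ links.

\begin{lemma}\label{lem:independent}
For each link $k$, choose a root $\beta_k$ that separates $\lambda_k$ and $\lambda_{k+1}$. Then the $\beta_k$ are linearly independent.
\end{lemma}
\begin{proof}
Let $L$ be their real span and $\Psi$ the system of roots in $L$. Denote orthogonal projection to $L$ by a bar. By Lemma~\ref{lem:weights}(2), $\lambda_k^+$ and $\lambda_{k+1}^+$ are incident for every $k<m$. By Lemma~\ref{lem:weights}(3), all the $\lambda_k^+$ are then pairwise incident. Since $\lambda_k^+-\lambda_k\in L$, it follows that
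\[
\ip{\bar\lambda_k}{\bar\lambda_l}=\ip{\bar\lambda_k^+}{\bar\lambda_l^+}-\delta(\lambda_k,\lambda_l).
\]
Let $\mathbb R^s$ have an orthonormal basis indexed by the blocks, and let $e_{[k]}$ be the basis vector of the block of $k$. The Gram matrix of the $m$ vectors $(\bar\lambda_k,e_{[k]})\in L\oplus\mathbb R^s$ is the identity plus the Gram matrix of the $\bar\lambda_k^+$. It is positive definite, so $\dim L\geq m-s$.
\end{proof}

Let $\cK'\subseteq(\cN_\bl,\bp)$ be defined by the conditions $(\sigma_k,\sigma_{k+1},h)\in\cB_{\lambda_k,\lambda_{k+1}}$ for all links $k$. By Lemma~\ref{lem:B}, $\cK'$ contains $\bp$ and is cut out by $2(m-s)$ equations.

\begin{prop}\label{prop:exists}
As sets, $\cK'$ and $\cK_\bl$ agree near $\bp$. In particular $\bp\in\cK_\bl$.
\end{prop}
\begin{proof}
They agree over $\hreg$, and every component of $\cK'$ has dimension at least $r+2s$. So it suffices to show that the part of $\cK'$ over $\h\setminus\hreg$ has smaller dimension.

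Describe each link by the equations \eqref{eq:B}. Call it \emph{special} at $h$ if one of the roots $h_0-h_a$ with $a\geq1$ vanishes at $h$. These roots separate $\lambda_k$ and $\lambda_{k+1}$. If the link is not special, then $z-h_0$ and $g(z)$ are nonzero, so each of $\sigma_k,\sigma_{k+1}$ determines the other. If it is special, the unique solution of \eqref{eq:B} is $z=z'=h_0$, so each of $\sigma_k,\sigma_{k+1}$ lies on a curve.

Thus a block with $N'\geq1$ special links contributes at most $N'+1$ to the dimension of the fibre over $h$, and any other block contributes at most $2$. If there are $N\geq1$ special links in total, the fibre has dimension at most $2s+N-1$. By Lemma~\ref{lem:independent}, $h$ then lies in one of finitely many subspaces of codimension $N$. If $N=0$, the fibre has dimension at most $2s$ and $h$ lies in a root hyperplane. In both cases the total dimension is less than $r+2s$.
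\end{proof}

\subsection{Smoothness}
We next compute the linear parts of the equations of $\cK'$. They will be expressed using weights of type $n$, the end of the chain in $(*)$. Write $\Pi(\lambda)$ for the set of weights of type $n$ incident to $\lambda$, and put $\Pi_k=\Pi(\lambda_k)$.

For $t$ on the chain let $\epsilon_t=\omega_t-\omega_{t+1}$, with $\omega_{n+1}=0$. Then $\epsilon_{t+1}-\epsilon_t=\alpha_{t+1}$. Fix $i$ on the chain and put $\epsilon^*=\epsilon_i-\alpha_i$. We have $W_{\omega_i}=W'\times W''$, where $W''$ is generated by $s_{i+1},\ldots,s_n$ and $W'$ by the remaining $s_t$ with $t\neq i$. The group $W''$ permutes $\epsilon_i,\ldots,\epsilon_n$ transitively and fixes $\epsilon^*$, while $W'$ fixes each of $\epsilon_i,\ldots,\epsilon_n$. So $\Pi(\omega_i)=\{\epsilon_i,\ldots,\epsilon_n\}$. For the adjacent pair $(\omega_i,\omega_j-\gamma)$ there are two computations.
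\begin{enumerate}
\item[(a)] If $j\geq i$ is on the chain, then $\Pi(\omega_j-\gamma)=s_\gamma\Pi(\omega_j)=\{\epsilon^*,\epsilon_{j+1},\ldots,\epsilon_n\}$. Its only element outside $\Pi(\omega_i)$ is $\epsilon^*$.
\item[(b)] If $j\leq i$, or $j$ is off the chain, then $\delta(\omega_j-\gamma,\epsilon_t)=\ip\gamma{\epsilon_t}$ for $t\geq i$. So the only element of $\Pi(\omega_i)$ outside $\Pi(\omega_j-\gamma)$ is $\epsilon_i$.
\end{enumerate}
Let $k<l$. If $k\not\sim l$ then $\Pi_l\subseteq\Pi_k$, by Lemma~\ref{lem:weights}(3). If $k\sim l$ then $\Pi_l\setminus\Pi_k$ has exactly one element, by (b). For a link $k$, write $\Pi_{k+1}\setminus\Pi_k=\{a_k\}$.

\begin{lemma}\label{lem:simplex}
The weights $a_k$ are affinely independent.
\end{lemma}
\begin{proof}
By (a), any two distinct elements of $\Pi_2\cup\cdots\cup\Pi_m$ differ by a root. So they are the vertices of a regular simplex, and it suffices to show that the $a_k$ are distinct.

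Suppose that $a=a_k=a_l$ with $k<l$. Then $a$ lies in $\Pi_{k+1}$ and $\Pi_{l+1}$, but not in $\Pi_k$ or $\Pi_l$. So $k+1<l$, and all four indices lie in one block. Let $a'$ be the element of $\Pi_{l+1}\setminus\Pi_{k+1}$. Since $a'\neq a$ and
\[
\Pi_{l+1}\setminus\Pi_k=\{a\}=\Pi_{l+1}\setminus\Pi_l,
\]
it lies in both $\Pi_k$ and $\Pi_l$. Hence $\Pi_l\setminus\Pi_{k+1}=\{a'\}$, and so
\[
\Pi_l\subseteq(\Pi_{k+1}\setminus\{a\})\cup\{a'\}\subseteq\Pi_k.
\]
This contradicts $k\sim l$.
\end{proof}

The singularity $X$ does not depend on $\bp$, so we are free to choose it. For $i$ on the chain, take a coordinate $t\colon E_i\to\PP^1$ whose zero is $E_i\cap E_{i+1}$, or is a point of $E_n^\circ$ if $i=n$. For $i_k$ on the chain define $p_k$ by $t(p_k)=\varepsilon^k$, where $\varepsilon>0$.

\begin{prop}\label{prop:smooth}
For small $\varepsilon$, the variety $\cK_\bl$ is smooth at $\bp$.
\end{prop}
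\begin{proof}
By Proposition~\ref{prop:exists}, it suffices to show that the $2(m-s)$ equations of $\cK'$ have independent linear parts.

Let $L_k$ be the space of linear forms on $T_{p_k}\cY_{\lambda_k}$ that vanish on $T_{p_k}E_{i_k}$. It contains $\h^*$ as a hyperplane. Fix a nonzero coset $L_k^1$ of $\h^*$. By Lemma~\ref{lem:B}, the tangent space of $\cB_{\lambda_k,\lambda_{k+1}}$ is defined by one form in $L_k^1$ and one form in $L^1_{k+1}$. If $k-1$ and $k$ are both links, they give two forms in $L_k^1$, with difference $\ell_k\in\h^*$. It remains to show that these $\ell_k$ are independent. By Lemma~\ref{lem:simplex}, this will follow once we prove that, for a suitable choice of $L_k^1$,
\begin{equation}\label{eq:ell}
\ell_k=a_{k-1}-a_k+O(\varepsilon).
\end{equation}

Fix such a $k$, and put $i=i_k$. By Lemma~\ref{lem:weights}(1), after applying $W$ we have
\[
\lambda_k=\omega_i,\qquad\lambda_{k+1}=\omega_{i_{k+1}}-\gamma^+,\qquad\lambda_{k-1}=w(\omega_{i_{k-1}}-\gamma^-).
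\]
Here $\gamma^\pm$ is the root of the path from $i$ to $i_{k\pm1}$, and $w=w''w'$ with $w'\in W'$ and $w''\in W''$. By (a) and (b), $a_k=\epsilon^*$ and $a_{k-1}=w''\epsilon_i$. Thus $a_{k-1}-a_k=w''\alpha_i$. The group $W_{\omega_i}$ acts on $\cY_{\omega_i}$ and fixes the central fibre pointwise, so it acts on $L_k^1$.

For $q\in E_i^\circ\setminus\{p_k\}$, let $\zeta(q)\in L_k^1$ be the form given by $\cB_{\omega_i,\omega_i-\alpha_i}$ at $(p_k,q)$. Take the coordinates of Lemma~\ref{lem:chain} for any path starting at $i$, with $u=u_1$. In them this correspondence has the equation $u(z-h_0)=u'(z-h_1)$, where $u'$ restricts to $u$ on $E_i$. So, up to a factor independent of $q$,
\begin{equation}\label{eq:zeta}
\zeta(q)=dz-h_0-\frac{u(q)}{u(p_k)-u(q)}\,\alpha_i.
\end{equation}
This formula extends $\zeta$ to $E_i\setminus\{p_k\}$, on which $\tau=\varepsilon^k/(\varepsilon^k-t)$ is an affine coordinate. After rescaling $L_k^1$ we may therefore write
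\[
\zeta(q)=\zeta_0+\tau(q)\,\alpha_i.
\]

For a neighbour $i'$ of $i$, let $q_{i'}=E_i\cap E_{i'}$. In the coordinates for a path that begins with $i,i'$ we have $u(q_{i'})=0$, so $\zeta(q_{i'})$ is proportional to $dz-h_0$ by \eqref{eq:zeta}. This has two consequences.

First, by \eqref{eq:B}, $\zeta(q_{i'})$ is the form given by the pair $(\omega_i,\omega_j-\gamma)$ whenever the path from $i$ to $j$ passes through $i'$. Hence
\[
\ell_k=\zeta(q^+)-w\,\zeta(q^-),
\]
where $q^\pm$ is $p_{k\pm1}$ if $i_{k\pm1}=i$, and otherwise is the point $q_{i'}$ in the direction of $i_{k\pm1}$.

Second, $\zeta(q_{i'})$ is fixed by $s_{i'}$, which exchanges $h_1$ and $h_2$. It is also fixed by the simple reflections orthogonal to $\alpha_i$, since these preserve $\cB_{\omega_i,\omega_i-\alpha_i}$. So it is fixed by every $v$ in the Weyl group of the component of $\Gamma\setminus\{i\}$ containing $i'$. For such $v$,
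\[
v\zeta_0=\zeta_0+\tau(q_{i'})(\alpha_i-v\alpha_i).
\]

Now $\tau(q_{i+1})=1$ if $i<n$, and $\tau(q_{i'})=O(\varepsilon)$ for the other neighbours. Therefore $w\zeta_0=\zeta_0+\alpha_i-w''\alpha_i+O(\varepsilon)$. Moreover $\tau(q^+)=1+O(\varepsilon)$ and $\tau(q^-)=O(\varepsilon)$. Substituting gives $\ell_k=w''\alpha_i+O(\varepsilon)$, which is \eqref{eq:ell}.
\end{proof}

\subsection{Recovering the Components}
There are finitely many admissible tuples, so one $\varepsilon$ serves for all of them. Fix the resulting $\bp$. The stabiliser $W_\bl$ of a tuple is generated by the reflections in the roots orthogonal to every $\lambda_k$.

\begin{theorem}\label{thm:components}
Let $X$ be a quotient surface singularity, or more generally a singularity of Dynkin shape that satisfies $(*)$. Then $\bl\mapsto\cD_\bl\cap\cD'$ is a bijection from the $W$-orbits of admissible tuples to the irreducible components of the semiuniversal base. If $\bl$ has $s$ blocks, the following hold for its component.
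\begin{enumerate}
\item It has dimension $r+2s-m$, and its normalisation is smooth.
\item The integral homology of the Milnor fibre $M$ is given by the exact sequence
\[
0\to H_2(M)\to Q\oplus\ZZ^s\xrightarrow{\ \psi\ }\ZZ^m\to H_1(M)\to0,
\]
where $\psi(\beta,e)_k=\ip{\lambda_k}\beta+\ip{e_{[k]}}{e}$. The intersection form is the restriction of minus the standard form on $Q\oplus\ZZ^s$, and $b_2(M)=r+s-m$.
\item The monodromy group on $H_2(M)$ is $W_\bl$, acting through $Q$.
\end{enumerate}
\end{theorem}
\begin{proof}
The finite map $\cK_\bl\to\cD_\bl$ has a single point above $\bp$. So $(\cD_\bl,\bp)$ is nonempty and irreducible, by Propositions~\ref{prop:exists} and~\ref{prop:smooth}. A point of $\cD$ over $\hreg/W$ determines $\bl$ up to $W$, so there are no inclusions between the germs of different orbits. By Proposition~\ref{prop:cover}, these germs are the components of $(\cD,\bp)$. Theorem~\ref{thm:versal}(2) now gives the bijection and the dimension.

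The group $W_\bl$ acts on the smooth germ $(\cK_\bl,\bp)$, and each reflection $s_\beta$ fixes the divisor $\beta(h)=0$ pointwise. So the quotient is smooth, by Chevalley's theorem. It maps finitely to $\cD_\bl$, and injectively over $\hreg/W$, so it is the normalisation. This proves (1).

For general $\sigma\in\cD_\bl$, Theorem~\ref{thm:versal}(3) shows that $\cZ_\sigma$ is the blowup of $V_h$ at $s$ points, one for each block. It is smooth and simply connected. The family $\cY_\rho$ identifies $H_2(V_h)$ with $Q$, so that $H_2(\cZ_\sigma)=Q\oplus\ZZ^s$. Outside a small ball about $o$ the family $\cZ$ is differentiably trivial. Thus $\cZ_\sigma$ is obtained from $M$ by attaching $m$ two-handles, whose cocores are deformations $C_{k,\sigma}$ of the curves $C_k$. The homology sequence of the pair gives the sequence in (2), with $\psi$ the intersection with the $C_{k,\sigma}$.

We may take $C_{k,\sigma}$ to be the strict transform of a curve through $\xi_k$ which specialises in $\cY_{\lambda_k}$ to a transversal of $E_{i_k}$. In $\cY_{w\rho}$ the curve $E_i$ has class $w\alpha_i$. So $C_{k,\sigma}$ pairs with $Q$ as $\lambda_k$, and it meets only the exceptional curve of the block of $k$, once. This is the formula for $\psi$. The vectors $(\lambda_k,e_{[k]})$ are independent, as their Gram matrix is the identity plus that of the $\omega_{i_k}$. So $\psi$ has rank $m$, which completes (2).

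These identifications trivialise the homology over the regular part of $(\cK_\bl,\bp)$. That space is a connected Galois cover of a dense open subset of $(\cD_\bl,\bp)$, and its group $W_\bl$ acts on $Q\oplus\ZZ^s$ through $Q$. The action on $H_2(M)$ is faithful, because $\ker\psi$ contains every root orthogonal to all the $\lambda_k$. This proves (3).
\end{proof}

\begin{remark}
The tuple $(\omega_{i_1},\ldots,\omega_{i_m})$ has $s=m$ and gives the Artin component. Near $\bp$ the space $\cK_\bl$ is then the $m$-fold fibre power of $\cY_\rho\to\h$, and blowing up the $m$ tautological sections is the simultaneous resolution. For cyclic groups, this is the component treated by quiver methods in \cite{Ma22}.
\end{remark}

\begin{example}
The group $\frac1{19}(1,7)$ has graph $[3,4,2]$, so $\g=\mathfrak{sl}_4$. A tuple consists of subsets of $\{1,2,3,4\}$ of sizes $1,2,2$, and $\delta$ counts the elements of the smaller set that are missing from the larger. Up to permutation, the admissible tuples are
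\[
(\{1\},\{1,2\},\{1,2\}),\qquad(\{1\},\{1,2\},\{1,3\}),\qquad(\{4\},\{1,2\},\{1,3\}).
\]
They have $3$, $2$ and $1$ blocks, so the components have dimensions $6$, $4$ and $2$.
\end{example}

\begin{example}
Let $\Gamma=E_8$, with self-intersection $-b$ at the branch vertex $c$ and $-2$ elsewhere. This is an icosahedral singularity, with $m=b-2$. In an admissible tuple the weights are either all equal, or differ pairwise by roots. In the second case take $\lambda_1=\omega_c$. The differences $\lambda_1-\lambda_k$ are then roots with coefficient $1$ at $c$. Such roots form a $2\times3\times5$ box, on which $W_{\omega_c}=\mathfrak S_2\times\mathfrak S_3\times\mathfrak S_5$ acts. Two of them differ by a root exactly when they differ in one coordinate. Counting orbits gives
\[
\begin{array}{c|cccccccc}
b&2&3&4&5&6&7&8&\geq9\\\hline
\text{components}&1&1&2&4&3&2&2&1
\end{array}
\]
and every component other than the Artin component has Milnor number $11-b$.
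\end{example}

The last example shows that the normalisation in Theorem~\ref{thm:components}(1) is needed.

\begin{example}
Let $\Gamma=D_r$ with $r\geq4$, with self-intersection $-5$ at the end of the long arm and $-2$ elsewhere. This is a dihedral singularity, and it is not sandwiched if $r\geq5$. In the usual coordinates the relevant weights are $\pm e_1,\ldots,\pm e_r$. Besides the Artin component there is just one other, given by $\bl=(e_1,e_2,e_3)$.

Take a small $h=(0,0,0,\eta_4,\ldots,\eta_r)$ with all $\eta_a\neq0$. Both links are special at $h$, so each confines $\sigma_2$ to a curve in the fibre of $\cY_{e_2}$. The two curves coincide, because the transposition of $e_1$ and $e_3$ acts trivially on this fibre and carries $\cB_{e_2,e_1}$ to $\cB_{e_2,e_3}$. So by Proposition~\ref{prop:exists} there is a point $(\sigma,h)\in\cK_\bl$ near $\bp$.

Let $h'$ be obtained from $h$ by changing the sign of $\eta_r$. The sign change in positions $3$ and $r$ fixes $e_1,e_2$, the sign change in positions $1$ and $r$ fixes $e_2,e_3$, and both send $h$ to $h'$. Hence $(\sigma,h')$ satisfies both link conditions, and also lies in $\cK_\bl$. But $h$ and $h'$ are not conjugate under $W_\bl$, which preserves the product $\eta_4\cdots\eta_r$. Thus $\cK_\bl/W_\bl\to\cD_\bl$ is not injective near $\bp$, and this component is not normal.
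\end{example}

\begin{thebibliography}{dJvS98}

\bibitem[Ar]{Ar} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem[BC]{BC} K.~Behnke and J.~A.~Christophersen, \emph{M-resolutions and deformations of quotient singularities}, Amer. J. Math. \textbf{116} (1994), 881--903.

\bibitem[Br68]{Br68} E.~Brieskorn, \emph{Rationale Singularit\"aten komplexer Fl\"achen}, Invent. Math. \textbf{4} (1968), 336--358.

\bibitem[Br70]{Br70} E.~Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2, 279--284.

\bibitem[BW]{BW} D.~Burns and J.~Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. \textbf{26} (1974), 67--88.

\bibitem[CS]{CS} H.~Cassens and P.~Slodowy, \emph{On Kleinian singularities and quivers}, Progr. Math. \textbf{162}, Birkh\"auser, 1998, 263--288.

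\bibitem[Ch]{Ch} J.~A.~Christophersen, \emph{On the components and discriminant of the versal base space of cyclic quotient singularities}, Lecture Notes in Math. \textbf{1462}, Springer, 1991, 81--92.

\bibitem[HJS]{HJS} B.~Han, J.~Jeon and D.~Shin, \emph{Invariants of deformations of quotient surface singularities}, arXiv:1803.00142.

\bibitem[dJvS91]{dJvS91} T.~de Jong and D.~van Straten, \emph{On the base space of a semi-universal deformation of rational quadruple points}, Ann. of Math. \textbf{134} (1991), 653--678.

\bibitem[dJvS94]{dJvS94} T.~de Jong and D.~van Straten, \emph{On the deformation theory of rational surface singularities with reduced fundamental cycle}, J. Algebraic Geom. \textbf{3} (1994), 117--172.

\bibitem[dJvS98]{dJvS98} T.~de Jong and D.~van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. \textbf{95} (1998), 451--522.

\bibitem[Ka]{Ka} J.~Karmazyn, \emph{Deformations of algebras defined by tilting bundles}, arXiv:1505.04049.

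\bibitem[KM]{KM} S.~Katz and D.~R.~Morrison, \emph{Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups}, J. Algebraic Geom. \textbf{1} (1992), 449--530.

\bibitem[KSB]{KSB} J.~Koll\'ar and N.~I.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. \textbf{91} (1988), 299--338.

\bibitem[Kr]{Kr} P.~B.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem[La1]{La} H.~B.~Laufer, \emph{Taut two-dimensional singularities}, Math. Ann. \textbf{205} (1973), 131--164.

\bibitem[La2]{La2} H.~B.~Laufer, \emph{Deformations of resolutions of two-dimensional singularities}, Rice Univ. Studies \textbf{59} (1973), 53--96.

\bibitem[Li]{Li} J.~Lipman, \emph{Double point resolutions of deformations of rational singularities}, Compositio Math. \textbf{38} (1979), 37--43.

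\bibitem[Ma22]{Ma22} B.~Makonzi, \emph{The Artin component and simultaneous resolution via reconstruction algebras of type $A$}, arXiv:2208.11966.

\bibitem[Ma23]{Ma23} B.~Makonzi, \emph{Deformations and simultaneous resolution of determinantal surfaces}, arXiv:2309.02982.

\bibitem[PS]{PS} H.~Park and D.~Shin, \emph{Smoothing components of normal surface singularities and Koll\'ar's conjecture}, arXiv:2612.16025.

\bibitem[Pi74]{Pi74} H.~Pinkham, \emph{Deformations of algebraic varieties with $\mathbb G_m$ action}, Ast\'erisque \textbf{20} (1974).

\bibitem[Pi83]{Pi83} H.~Pinkham, \emph{Factorization of birational maps in dimension $3$}, Proc. Sympos. Pure Math. \textbf{40}, Part 2, Amer. Math. Soc., 1983, 343--371.

\bibitem[Ri]{Ri} O.~Riemenschneider, \emph{Deformationen von Quotientensingularit\"aten (nach zyklischen Gruppen)}, Math. Ann. \textbf{209} (1974), 211--248.

\bibitem[Sl]{Sl} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.

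\bibitem[St91]{St91} J.~Stevens, \emph{On the versal deformation of cyclic quotient singularities}, Lecture Notes in Math. \textbf{1462}, Springer, 1991, 302--319.

\bibitem[St93]{St93} J.~Stevens, \emph{Partial resolutions of quotient singularities}, Manuscripta Math. \textbf{79} (1993), 7--11.

\bibitem[St09]{St09} J.~Stevens, \emph{The versal deformation of cyclic quotient singularities}, arXiv:0906.1430.

\bibitem[St17]{St17} J.~Stevens, \emph{Simple surface singularities}, Algebr. Geom. \textbf{4} (2017), 160--176.

\bibitem[Tj]{Tj} G.~N.~Tjurina, \emph{Absolute isolatedness of rational singularities and triple rational points}, Funct. Anal. Appl. \textbf{2} (1968), 324--333.

\bibitem[Wa76]{Wa76} J.~Wahl, \emph{Equisingular deformations of normal surface singularities, I}, Ann. of Math. \textbf{104} (1976), 325--356.

\bibitem[Wa79]{Wa79} J.~Wahl, \emph{Simultaneous resolution of rational singularities}, Compositio Math. \textbf{38} (1979), 43--54.

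\end{thebibliography}
\end{document}
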